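\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{conjecture}{Conjecture}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\KL}{\mathrm{KL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cc}{cc}

\title{Chromatic number, nonzero eigenvalues, and the square root barrier in the log-rank conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a graph whose adjacency matrix has $r$ nonzero eigenvalues can be colored with $\exp(O(r^{1/2-\varepsilon}))$ colors, where $\varepsilon>0$ is an absolute constant. More generally, every $(0,1)$-matrix of rank $r$ has deterministic communication complexity $O(r^{1/2-\varepsilon})$. This lowers the exponent $1/2$ obtained by Lovett (2014) and by Sudakov and Tomon (2023) towards the log-rank conjecture of Lov\'asz and Saks (1988).

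Our main lemma says that, after a suitable reweighting, a substantial part of the rows is covered by few small balls. To prove it, we use the fact that a $(0,1)$-matrix equals its Schur square to recover a row from a low tensor power of that row.
\end{abstract}

\section{Introduction}

Consider a graph $G$ with adjacency matrix $A$ and chromatic number $\chi(G)$. This paper is about how much the eigenvalues of $A$ say about $\chi(G)$.

Lower bounds are by now well developed. Writing $s^+$ and $s^-$ for the sums of the squares of the positive and of the negative eigenvalues, Ando and Lin \cite{AL} proved that $\chi(G)\ge 1+s^+/s^-$. Coutinho, Spier and Zhang \cite{CSZ} extended this to the vector chromatic number. They also approached the Bollob\'as--Nikiforov conjecture by studying Schur squares of matrices of bounded rank, and that conjecture has since been settled by Coutinho, Liu, Spier, Tang and Zhang (see \cite{ZY}).

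For a matrix of general rank, the argument of \cite{CSZ} splits its Gram vectors into orthants, at a price exponential in the rank. Whether such a price is necessary is the central question about spectral \emph{upper} bounds for $\chi(G)$. If $A$ has $r$ nonzero eigenvalues, counted with multiplicity, then it has at most $2^r$ distinct rows, and so $\chi(G)\le 2^r$. Our first result is the following.

\begin{theorem}\label{thm:chi}
There is an absolute constant $\varepsilon>0$ such that every graph $G$ whose adjacency matrix has rank $r$ satisfies
\[\log\chi(G)=O(r^{1/2-\varepsilon}).\]
\end{theorem}

The problem goes back to van Nuffelen \cite{vN}, whose proposed bound $\chi(G)\le r$ was refuted by Alon and Seymour \cite{AS}. It is best known in the form given to it by Lov\'asz and Saks. For a $(0,1)$-matrix $M$, let $\cc(M)$ be its deterministic communication complexity: the number of bits that two players, holding a row and a column, must exchange to learn the corresponding entry.

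\begin{conjecture}[Lov\'asz and Saks \cite{LS}]\label{conj}
If a $(0,1)$-matrix $M$ has real rank $r\ge2$, then $\cc(M)$ is bounded by a polynomial in $\log r$.
\end{conjecture}

The polynomial must be at least quadratic, up to lower order factors \cite{GPW}. For a long time all upper bounds were linear in $r$, the best being Kotlov's \cite{Kot}. Lovett \cite{Lov} then proved $\cc(M)=O(\sqrt r\log r)$, and Sudakov and Tomon \cite{ST} removed the logarithm. To our knowledge, no bound with an exponent below $1/2$ was known. We prove one.

\begin{theorem}\label{thm:cc}
There is an absolute constant $\varepsilon>0$ such that every $(0,1)$-matrix $M$ of rank $r$ satisfies $\cc(M)=O(r^{1/2-\varepsilon})$.
\end{theorem}

Both theorems come from a statement about constant submatrices.

\begin{theorem}\label{thm:rect}
There is an absolute constant $\varepsilon>0$ such that every $(0,1)$-matrix of rank $r$ has a constant submatrix containing a fraction $\exp(-O(r^{1/2-\varepsilon}))$ of its entries.
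\end{theorem}

Indeed, Nisan and Wigderson \cite{NW} (see also \cite{Lov}) showed that if every $(0,1)$-matrix of rank at most $r$ has a constant submatrix with a fraction $2^{-c(r)}$ of its entries, then $\cc(M)=O(\log^2r+\sum_{0\le i\le\log_2 r}c(r/2^i))$. This gives Theorem~\ref{thm:cc}. A protocol for $A$ partitions it into at most $2^{\cc(A)}$ constant submatrices, and the diagonal entries lying in any one of them index an independent set. This gives Theorem~\ref{thm:chi}.

\subsection{Proof Strategy}

We first reweight the rows and columns so as to minimize the density of ones, with penalties for relative entropy and for the log-determinants of two second moment matrices. At the minimum, the centered matrix has singular values at most about $r^{-1/2}$. Moreover, a further reweighting of small entropy can change the second moments appreciably in only about $\sqrt r$ directions.

We then recover a row from $\ell$ copies of a unit vector that encodes it, where $\ell$ is polynomially smaller than $\sqrt r$. Because $M\circ M=M$, each entry of the row is close to a quadratic form in this vector. The resulting estimates have variance about $\sqrt r/\ell$, which is only slightly too large. We apply to them a function that is flat to high order at $0$ and $1$, and project onto the row space. What survives of the noise are high Schur powers of its covariance matrix, and these are negligible. So the rows are approximate joint eigenvalues of Hermitian matrices of order $r^{O(\ell)}$, which forces them to form few clusters. This way of using tensor powers is inspired by the lower bounds for locally decodable codes of Kerenidis and de Wolf \cite{KdW} and of Alrabiah, Guruswami, Kothari and Manohar \cite{AGKM}.

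The Schur powers are negligible only if the relevant unit functions rarely take values near $r^{1/4}$. We show that many orthogonal functions with such spikes would allow the density of $M$ to be increased indefinitely, which is absurd.

\subsection{Organization}

In Section~\ref{sec:red} we state three lemmas and deduce Theorem~\ref{thm:rect} from them. Section~\ref{sec:reg} constructs the reweighting, Section~\ref{sec:spikes} removes the spikes, and Section~\ref{sec:cover} contains the tensor power argument.

\subsection{Quick reference for notations}

\begin{enumerate}
\item $M$ is a $(0,1)$-matrix indexed by $X\times Y$, and $M_x$ is its row at $x$. From now on $r$ is a sufficiently large upper bound for the ranks of $M$ and $J-M$, where $J$ is the all-one matrix.
\item Measures are probability measures, and $\KL(\mu'\|\mu)=\E_{\mu'}\log(\mu'/\mu)$. We write $K(\mu,\nu)$ for the mean of a matrix $K$ under $\mu\times\nu$.
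\item Given $\mu$ and $\nu$, a matrix $K$ indexed by $X\times Y$ acts by $(Kg)(x)=\E_{y\sim\nu}K(x,y)g(y)$, with adjoint $K^\T$. Singular values, inner products and the norms $\|f\|_1,\|f\|_2$ of functions refer to these measures. The Euclidean norm of a vector is $|\cdot|$.
\item $\|\cdot\|_\op$, $\|\cdot\|_F$ and $\|\cdot\|_{\tr}$ are the operator, Frobenius and trace norms. If $K(x,y)=\langle\Phi(x),\Phi'(y)\rangle$, then $\|K\|_{\tr}^2\le\E|\Phi|^2\,\E|\Phi'|^2$. The singular value decomposition gives a \emph{balanced} factorization, in which $\E\,\Phi\Phi^\T=\E\,\Phi'\Phi'^\T$ is the diagonal matrix of singular values.
\item We fix a small absolute constant $\gamma>0$ in Section~\ref{sec:spikes}, and afterwards a much smaller $\varepsilon>0$. We put
\[\theta=r^{-\varepsilon},\qquad R=\theta^2\sqrt r,\qquad L=64\,\theta^{-3}\sqrt r\log r.\]
\item $s\lesssim t$ means $s\le r^{O(\varepsilon)}t$ for large $r$, where the implied constant may depend on $\gamma$ but not on $\varepsilon$. Thus $L\lesssim\sqrt r\lesssim R$.
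\end{enumerate}

We use three standard inequalities.
\begin{itemize}
\item \emph{Grothendieck} \cite{Ver}: if $W$ is a real matrix and $\alpha_i,\beta_j$ are vectors of norm at most $1$, then $\sum W_{ij}\langle\alpha_i,\beta_j\rangle\le2\max_{s_i,t_j=\pm1}\sum W_{ij}s_it_j$.
\item \emph{Matrix Khintchine} \cite{Tro}: if $H_i$ are Hermitian of order $n$ and $g_i$ are independent standard Gaussians, then $\E\|\sum g_iH_i\|_\op\le(2\log(2n)\|\sum H_i^2\|_\op)^{1/2}$.
\item \emph{Sudakov} \cite{Ver}: if $g$ is a standard Gaussian vector and $\E\sup_{f\in W}\langle g,f\rangle\le w$, then $W$ is covered by $\exp(O(w^2/\eta^2))$ balls of radius $\eta$.
\end{itemize}

\section{From clusters of rows to constant submatrices}\label{sec:red}

\subsection{The square root bound}

We need the known approach for densities near $1/2$ and near $0$. Part (a) below is a weighted form of the density decrement of Sudakov and Tomon \cite{ST}, and the last step of part (b) is due to Gavinsky and Lovett \cite{GL}.

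\begin{lemma}\label{lem:sqrt}
Let $p=M(\mu,\nu)\le1/2$.
\begin{enumerate}
\item[(a)] There are measures $\mu'\le2\mu$ and $\nu'\le2\nu$ with $M(\mu',\nu')\le p-\frac1{250}\min\{p,\sqrt{p/r}\}$.
\item[(b)] $M$ vanishes on some $S\times T$ with $\mu(S)\nu(T)\ge\exp(-O(1+\sqrt{pr}))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\delta$ be the largest possible decrease. If $f,g$ have mean zero and are bounded by $1$, we may use the measures $\mu,(1\pm f)\mu$ and $\nu,(1\pm g)\nu$. It follows that each of $\langle f,M1\rangle$, $\langle1,Mg\rangle$ and $\langle f,Mg\rangle$ is at most $\delta$ in absolute value. Hence $|\langle f,(M-pJ)g\rangle|\le8\delta$ for all $f,g$ bounded by $1$.

Take a balanced factorization $\Phi,\Phi'$ of $M$. As $\|M\|_{\tr}\le\sqrt{pr}$, the sets $S,T$ on which $|\Phi|^2,|\Phi'|^2\le4\sqrt{pr}$ have measure at least $3/4$. By Grothendieck's inequality,
\[\tfrac12\left(\tfrac9{16}p-8\delta\right)\le(1-p)\,\E[M1_{S\times T}]=\E[(M-p)M1_{S\times T}]\le64\,\delta\sqrt{pr},\]
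and (a) follows.

(b) After $O(1+\sqrt{pr})$ applications of (a), the density is at most $1/(8r)$. For the resulting measures, the set $S$ of rows of density at most $1/(4r)$ has measure at least $1/2$. These rows are spanned by at most $r$ of them, so they all vanish on a set $T$ of measure at least $3/4$.
\end{proof}

\subsection{Regular pairs}

Given $\mu,\nu$ of full support, put $p=M(\mu,\nu)$ and
\[d(x)=\E_\nu M(x,\cdot),\qquad\beta(y)=\E_\mu M(\cdot,y)-p,\qquad C(x,y)=M(x,y)-d(x)-\beta(y).\]
We call $C$ the \emph{centered matrix}. Its entries lie in $[-2,2]$, its rows and columns have mean zero, and its rank is at most $r$.

The pair $(\mu,\nu)$ is \emph{regular} if there are vectors $a_x,b_y\in\mathbb R^{r+1}$ and a matrix $B$ for which the following hold, together with their counterparts with rows and columns exchanged.
\begin{enumerate}
\item[(R1)] $C(x,y)=a_x^\T Bb_y$, where $\|B\|_\op\le2/R$, $|a_x|\le r^4$ and $\E_\mu aa^\T\preceq I$. Moreover, every function $w$ on $X$ satisfies
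\[|B^\T\E_\mu[wa]|^2\le\|C^\T w\|_2^2+r^{-2}\|w\|_1^2.\]
\item[(R2)] $\|C\|_\op\le1/R$, and $R\,C(\mu',\nu')\ge-\KL(\mu'\|\mu)-\KL(\nu'\|\nu)$ for all $\mu',\nu'$.
\item[(R3)] For every $\mu'$, the eigenvalues $\lambda_i$ of $\Delta=\E_{\mu'}aa^\T-\E_\mu aa^\T$ satisfy
\[\sum_i\min\{\lambda_i^2,|\lambda_i|\}\le L\cdot\KL(\mu'\|\mu).\]
\end{enumerate}
Separating the eigenvalues with $|\lambda_i|\le1$ from the others, (R3) gives
\begin{equation}\label{eq:split}
\Delta=\Delta_1+\Delta_2,\qquad\|\Delta_1\|_F^2+\|\Delta_2\|_{\tr}\le L\cdot\KL(\mu'\|\mu).
\end{equation}

The next three sections prove the following lemmas, in this order.

\begin{lemma}\label{lem:reg}
Suppose $\mu_0,\nu_0$ have full support and $M(\mu_0,\nu_0)\le1/2-3\theta$. Then there is a regular pair with $p\le1/2-2\theta$ and $\KL(\mu\|\mu_0)+\KL(\nu\|\nu_0)\le R$.
\end{lemma}

\begin{lemma}\label{lem:V}
For every regular pair there is a subspace $V\subseteq L^2(\nu)$, with orthogonal projection $P$, such that:
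\begin{enumerate}
\item[(V1)] $V$ is orthogonal to $1,\beta,\beta^2$, and $\E_\mu\|C_x-PC_x\|_2^2\lesssim r^{-2\gamma}$;
\item[(V2)] for some matrix $Q$ with $\|Q\|_\op\le2$, the coordinates of $y\mapsto Qb_y$ form an orthonormal basis of $V$;
\item[(V3)] for some $h_0\lesssim r^{1/4-\gamma}$, every $F\in V$ satisfies $\nu(|F|>h_0\|F\|_2)\le2r^{-10}$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:cover}
For every regular pair with $p\le1/2-2\theta$, some set of rows of $\mu$-measure at least $\theta$ is covered by $\exp(\theta\sqrt r)$ balls of radius $\theta$ in $L^2(\nu)$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:rect}]
Call a set of rows or columns \emph{large} if its uniform measure is at least $\exp(-O(\theta\sqrt r))$. Replacing $M$ by $J-M$ if necessary, assume its uniform density is at most $1/2$. Applying Lemma~\ref{lem:sqrt}(a) $O(\theta\sqrt r)$ times, we find $\mu_0,\nu_0$, at most $\exp(O(\theta\sqrt r))$ times the uniform measures, with $M(\mu_0,\nu_0)\le1/2-3\theta$. Restrict $M$ to their supports and apply Lemmas~\ref{lem:reg} and~\ref{lem:cover}.

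We have $\E_\mu(\log(\mu/\mu_0))_+\le R+1$. So the rows with $\log(\mu/\mu_0)>2(R+1)/\theta$ have $\mu$-measure at most $\theta/2$. After discarding them, one of the balls still contains a large set $S$ of rows.

Fix $x_0\in S$. Each row of $S$ differs from $M_{x_0}$ on a set of $\nu$-measure at most $4\theta^2$. Discard the columns on which more than $16\theta^2|S|$ of these rows differ from $M_{x_0}$, and also those with $\log(\nu/\nu_0)>4(R+1)$. Each step removes $\nu$-measure at most $1/4$. Hence $M_{x_0}$ is constant on a large set $T$ of remaining columns.

On $S\times T$, one of $M$ and $J-M$ has uniform density at most $16\theta^2$. Lemma~\ref{lem:sqrt}(b) now gives a constant submatrix whose two sides are large.
\end{proof}

\section{Proof of Lemma~\ref{lem:reg}}\label{sec:reg}

Among the rows of $M$, choose a basis of the row space spanning the largest volume. By Cramer's rule, $M(x,y)=\langle u_x,v_y\rangle$ with $u_x,v_y\in[-1,1]^r$. Let $\hat u_x=(1,u_x)$ and $\hat v_y=(1,v_y)$, and put
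\[\Sigma_\mu=r^{-6}I+\E_\mu\hat u\hat u^\T,\qquad\Sigma_\nu=r^{-6}I+\E_\nu\hat v\hat v^\T.\]
Let $(\mu,\nu)$ minimize
\[\mathcal F(\mu,\nu)=M(\mu,\nu)+\frac{\KL(\mu\|\mu_0)+\KL(\nu\|\nu_0)}R+\frac{\theta\,(\log\det\Sigma_\mu+\log\det\Sigma_\nu)}{16\,r\log r}.\]
Each determinant lies between $r^{-6(r+1)}$ and $2^{r+1}$, so the last term varies by at most $\theta$. Comparing with $(\mu_0,\nu_0)$ gives the bounds on $p$ and on the relative entropies.

Set $a_x=\Sigma_\mu^{-1/2}\hat u_x$ and $b_y=\Sigma_\nu^{-1/2}\hat v_y$. The minimizer has full support, because $t\log t$ has slope $-\infty$ at $0$. Thus the linear term of $\mathcal F$ vanishes there, and for all $\mu',\nu'$,
\begin{align*}
0&\le\mathcal F(\mu',\nu')-\mathcal F(\mu,\nu)\\
&=C(\mu',\nu')+\frac{\KL(\mu'\|\mu)+\KL(\nu'\|\nu)}R-\frac{\theta}{16\,r\log r}\sum_\lambda\big(\lambda-\log(1+\lambda)\big).
\end{align*}
Here $\lambda$ runs over the eigenvalues of $\E_{\mu'}aa^\T-\E_\mu aa^\T$ and of $\E_{\nu'}bb^\T-\E_\nu bb^\T$. Since $\lambda-\log(1+\lambda)\ge\frac14\min\{\lambda^2,|\lambda|\}$, we obtain the second part of (R2), and taking $\nu'=\nu$ gives (R3). For unit functions $f,g$ of mean zero, take $\mu'=(1+tf)\mu$ and $\nu'=(1-tg)\nu$. Letting $t\to0$ gives $\langle f,Cg\rangle\le1/R$, which completes (R2).

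Finally, $C(x,y)=\langle u_x-\E_\mu u,v_y-\E_\nu v\rangle=\hat u_x^\T B_0\hat v_y$ with $\|B_0\|_\op\le r+1$. Put $B=\Sigma_\mu^{1/2}B_0\Sigma_\nu^{1/2}$. Without the terms $r^{-6}I$, its norm would be $\|C\|_\op$. These terms change each square root by at most $r^{-3}$ in norm, so $\|B\|_\op\le1/R+O(r^{-3/2})\le2/R$. Also
\[|B^\T\E_\mu[wa]|^2=\|C^\T w\|_2^2+r^{-6}\,|B_0^\T\E_\mu[w\hat u]|^2,\]
and the last term is at most $r^{-6}(r+1)^3\|w\|_1^2$. The other parts of (R1) are immediate. \qed

\section{Proof of Lemma~\ref{lem:V}}\label{sec:spikes}

Throughout this section $(\mu,\nu)$ is a regular pair. The next two lemmas also hold with rows and columns exchanged.

\subsection{Two consequences of regularity}

The first lemma says that $C$ maps nonnegative functions to almost nonnegative functions.

\begin{lemma}\label{lem:pos}
Let $0\le w\le r^{10}$ be a function on $X$ with $\|w\|_1\le\alpha$, where $\alpha\ge1/r$. Then $g=RC^\T w$ satisfies $\|g_-\|_2+\|g\|_1=O(\alpha\log r)$.
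\end{lemma}

\begin{proof}
Apply (R2) with $\mu'$ proportional to $(w+\alpha)\mu$, and with $\nu'$ equal to $\nu$ conditioned on a set $E$. As $C^\T1=0$, we get
\[\E_\nu[g\mid E]\ge-2\alpha\big(12\log r+\log(1/\nu(E))\big).\]
Hence $\nu(g<-2\alpha(12\log r+t))\le e^{-t}$ for $t\ge0$, which bounds $\|g_-\|_2$. Since $g$ has mean zero, $\|g\|_1=2\|g_-\|_1$.
\end{proof}

The second lemma says that weighting by the square of a well spread random linear function has little effect on a fixed family of functions.

\begin{lemma}\label{lem:dec}
Let $\xi$ be a finitely supported random vector with $|\xi|\le1$ and $\E\,\xi\xi^\T\preceq I/N$. Let a measure $\mu'$ and a vector-valued function $\Phi$ on $X$ satisfy $|\Phi|^2\mu'\le e^D\mu$, where $1\le D\le N/L$. Then
\[\E_\xi\big\|\E_{\mu'}[\langle\xi,a\rangle^2\Phi\Phi^\T]\big\|_\op\le\|\E_{\mu'}\Phi\Phi^\T\|_\op+16\sqrt{LD/N}\,\big(1+\E_{\mu'}|\Phi|^2\big).\]
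\end{lemma}

\begin{proof}
Put $q_\xi(x)=\langle\xi,a_x\rangle^2-\E_\mu\langle\xi,a\rangle^2$. If $0\le w\le e^D$, the measure proportional to $(1+w)\mu$ has relative entropy at most $2D$. With $\Delta$ its matrix from (R3), we have $\E_\mu[wq_\xi]=(1+\|w\|_1)\,\xi^\T\Delta\xi$. By \eqref{eq:split},
\[\E_\xi|\xi^\T\Delta\xi|\le\|\Delta_1\|_F/\sqrt N+\|\Delta_2\|_{\tr}/N\le4\sqrt{LD/N}.\]
Therefore $\E_\xi|\E_\mu[wq_\xi]|\le4\sqrt{LD/N}\,(2+\|w\|_1)$ whenever $|w|\le e^D$.

Now apply Grothendieck's inequality to the matrix with entries $\Pr(\xi)\mu'(x)|\Phi(x)|^2q_\xi(x)$, assigning to $x$ the unit vector $\Phi(x)\Phi(x)^\T/|\Phi(x)|^2$. This yields
\[\E_\xi\|\E_{\mu'}[q_\xi\Phi\Phi^\T]\|_F\le8\sqrt{LD/N}\,(2+\E_{\mu'}|\Phi|^2).\]
The lemma follows because $\E_\mu\langle\xi,a\rangle^2\le1$.
\end{proof}

We will combine this with the following form of Cauchy--Schwarz, valid for any measure. If $0\le G\le g^2/\kappa$, then
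\begin{equation}\label{eq:cs}
|\E[G\Phi]|^2\le\kappa^{-2}\,\E[g^2]\,\|\E[g^2\Phi\Phi^\T]\|_\op.
\end{equation}

\subsection{There are few spiky functions}

Put $\sigma=r^{-1/2-\gamma}$ and $h=r^{1/4-2\gamma}$. Let $U\subseteq L^2(\mu)$ be spanned by the singular functions of $C$ with singular value at least $\sigma$. A unit function $f\in U$ is \emph{spiky} if $\|f1_{|f|>h}\|_2>r^{-2\gamma}$.

\begin{proposition}\label{prop:spiky}
If $\gamma$ is a sufficiently small absolute constant and $\varepsilon\le\gamma$, then every orthonormal family of spiky functions has fewer than $r^{1-2\gamma}$ members.
\end{proposition}

\begin{proof}
Suppose not, and let $f$ be a uniformly random member of such a family. Put $\tau=1/400$. In this proof, $s\lessapprox t$ means $s\le r^{O(\gamma)}t$, with an implied constant independent of $\gamma$ and $\varepsilon$.

\medskip\noindent\emph{Step 1: almost nonnegative linear functions.}
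Changing signs, we may assume that $w=f1_{f>h}$ has $\|w\|_2^2\ge r^{-4\gamma}/2$. Note that $0\le w\le f^2/h$ and $w\le2/\sigma\le r$. Define
\[g'=RC^\T w,\qquad g=RCg'.\]
Both have norm at most $1$ and are bounded by $2R$. We have $\|g'\|_2\ge R\sigma\langle w,f\rangle\gtrapprox1$ and $\|g\|_2\ge\langle g,w\rangle=\|g'\|_2^2$. Thus, for every $f$,
\begin{equation}\label{eq:main}
\langle g,Cg'\rangle=\|g\|_2^2/R\gtrapprox r^{-1/2}.
\end{equation}
Apply Lemma~\ref{lem:pos} to $w$ and then to $g'_+$, and use $\|RCg'_-\|_2\le\|g'_-\|_2$. This gives
\begin{equation}\label{eq:pure}
\|g'_-\|_2+\|g'\|_1+\|g_-\|_2+\|g\|_1\lessapprox r^{-1/4}.
\end{equation}

\medskip\noindent\emph{Step 2: spreading them out.}
By (R1), $Cu=\langle B\,\E_\nu[ub],a\rangle$ for every $u\in L^2(\nu)$, and the linear map $u\mapsto B\,\E_\nu[ub]$ has norm at most $2/R$. In particular $f=\langle\xi_f,a\rangle$, where $\xi_f$ is the image of $f$ under a linear map of norm at most $2/(R\sigma)\lessapprox1$. After scaling, Lemma~\ref{lem:dec} applies to $\xi_f$ with $N=r^{1-2\gamma}$.

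The operator $\E_f[w\otimes w]$ on $L^2(\mu)$ has trace at most $1$. So it has at most $r^{3/5}$ orthonormal eigenfunctions with eigenvalue above $r^{-3/5}$, and the eigenvalue equation bounds each of them by $r^2$ pointwise. Let $\hat w$ be the projection of $w$ onto their orthogonal complement. Using them as the coordinates of $\Phi$ in \eqref{eq:cs} and Lemma~\ref{lem:dec}, we get
\[\E_f\|w-\hat w\|_2^2\lessapprox h^{-2}(1+r^{-1/4}r^{3/5})\lessapprox r^{-2\tau}.\]
Put $\hat g'=RC^\T\hat w$ and $\hat g=RC\hat g'$. These are bounded by $2R$. Since $\E_f[\hat w\otimes\hat w]\preceq r^{-3/5}I$, we can write $\hat g=\langle\xi,a\rangle$ and $\hat g'=\langle\xi',b\rangle$ with
\begin{equation}\label{eq:xi}
|\xi|\le2,\qquad\E_f\,\xi\xi^\T\preceq4r^{-3/5}I,\qquad\E_f\|g-\hat g\|_2^2\lessapprox r^{-2\tau}.
\end{equation}
Here and below, every definition and estimate for the rows has a primed counterpart for the columns.

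Let $\kappa=r^{1/4-2\tau}$ and $G=(\hat g-\kappa)_+$, so that $0\le G\le\hat g^2/\kappa$ and $\hat g-G=\min\{\hat g,\kappa\}$. We have $\|\min\{g,\kappa\}\|_2^2\le\kappa\|g\|_1+\|g_-\|_2^2$. Hence \eqref{eq:pure} and \eqref{eq:xi} give $\E_f\|\hat g-G\|_2^2\lessapprox r^{-2\tau}$. So there is a set $X_*$ with $\mu(X_*)\ge1/2$ such that
\begin{equation}\label{eq:good}
\E_f\,(\hat g(x)-G(x))^2\lessapprox r^{-2\tau}\qquad\text{for all }x\in X_*,
\end{equation}
and likewise a set $Y_*$.

\medskip\noindent\emph{Step 3: a pair whose density cannot be increased.}
Put $\rho=r^{5\tau}$. Among measures supported on $X_*$ and $Y_*$, let $(\tilde\mu,\tilde\nu)$ maximize
\[C(\tilde\mu,\tilde\nu)-\big(\KL(\tilde\mu\|\mu)+\KL(\tilde\nu\|\nu)\big)/\rho.\]
On $X_*$, the measure $\tilde\mu(x)$ is proportional to $\mu(x)\exp(\rho\,\E_{\tilde\nu}C(x,\cdot))$. As $|C|\le2$, we have $\tilde\mu\le2e^{4\rho}\mu$. Let $\bar a=\E_{\tilde\mu}a$ and $\bar b=\E_{\tilde\nu}b$. The centered matrix of the new pair is $\tilde C(x,y)=(a_x-\bar a)^\T B(b_y-\bar b)$. Exactly as in Section~\ref{sec:reg},
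\begin{equation}\label{eq:up}
\rho\,\tilde C(\mu',\nu')\le\KL(\mu'\|\tilde\mu)+\KL(\nu'\|\tilde\nu)\quad\text{for all }\mu',\nu',\qquad\|\tilde C\|_\op\le1/\rho.
\end{equation}
Norms and pairings involving $\tilde C$ and its pieces are taken with respect to $(\tilde\mu,\tilde\nu)$.

Let $\Sigma=\E_\mu aa^\T$ and $\Delta=\E_{\tilde\mu}aa^\T-\Sigma$. Let $\Pi$ project onto the eigenvectors of $\Delta$ with $|\lambda|>r^{-\tau}$, and let $\Pi_\perp=I-\Pi$. By (R3),
\begin{equation}\label{eq:Pi}
\operatorname{rank}\Pi+\E_{\tilde\mu}|\Pi a|^2\lessapprox r^{1/2+7\tau},\qquad\E_{\tilde\mu}[\Pi_\perp aa^\T\Pi_\perp]\preceq2I.
\end{equation}
Define $K_0(x,y)=(a_x-\bar a)^\T\Pi_\perp B\,\Pi'_\perp(b_y-\bar b)$, so that $\|K_0\|_\op\le4/R$. The difference $\tilde C-K_0$ is the sum of three similar matrices, with middle factors $\Pi B\Pi'$, $\Pi B\Pi'_\perp$ and $\Pi_\perp B\Pi'$. Factoring each through the range of $\Pi$ or of $\Pi'$, we obtain from \eqref{eq:Pi} that
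\[\|\tilde C-K_0\|_{\tr}\lessapprox r^{1/2+7\tau}/R\lessapprox r^{7\tau}.\]

Write $\tilde C-K_0=K_1+K_2$, where $K_1$ collects the singular values that are at least $1/r$. A balanced factorization $\Phi,\Phi'$ of $K_1$ satisfies
\[\E_{\tilde\mu}|\Phi|^2\lessapprox r^{7\tau},\qquad\|\E_{\tilde\mu}\Phi\Phi^\T\|_\op\le1/\rho+4/R\lessapprox r^{-5\tau}.\]
Also $|\Phi|\le r^{O(1)}$ pointwise, since the entries of $\tilde C-K_0$ are at most $r^{O(1)}$ in absolute value. Nothing in this step depends on the random choice of $f$.

\medskip\noindent\emph{Step 4: increasing the density.}
The following estimates hold in expectation over $f$:
\begin{enumerate}
\item[(i)] $\|g-\hat g\|_2^2+\E_{\tilde\mu}(\hat g-G)^2\lessapprox r^{-2\tau}$;
\item[(ii)] $\E_{\tilde\mu}\hat g^2\lessapprox1$ and $\|\E_{\tilde\mu}[\hat g^2\Phi\Phi^\T]\|_\op\lessapprox r^{-5\tau}$;
\item[(iii)] $|\Pi\Sigma\xi|^2+\langle\bar a,\xi\rangle^2\lessapprox r^{-2\tau}$.
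\end{enumerate}
Indeed, (i) follows from \eqref{eq:xi} and \eqref{eq:good}. For (ii), apply Lemma~\ref{lem:dec} to $\xi/2$, with the functions $1$ and $\Phi$, with $N=r^{3/5}$ and with $D=O(\rho)$; here $\sqrt{LD/N}\lessapprox r^{-17\tau}$. By \eqref{eq:xi} and \eqref{eq:Pi}, the expectation in (iii) is $\lessapprox r^{-3/5}r^{1/2+7\tau}=r^{-33\tau}$. By Markov's inequality, we may fix one $f$ for which (i)--(iii) and their primed counterparts all hold.

By (iii), and because $\|\Pi_\perp\Delta\|_\op\le r^{-\tau}$ and $|\Pi_\perp\bar a|^2\le2$, the vector
\[\E_{\tilde\mu}[\hat g\,\Pi_\perp(a-\bar a)]=\Sigma\xi-\Pi\Sigma\xi+\Pi_\perp\Delta\xi-\langle\bar a,\xi\rangle\Pi_\perp\bar a\]
is at distance $\lessapprox r^{-\tau}$ from $\Sigma\xi$. Moreover, $\langle\hat g,C\hat g'\rangle=(\Sigma\xi)^\T B(\Sigma'\xi')$. Together with (i) and (ii), this shows that consecutive members of the list
\[\langle g,Cg'\rangle,\qquad\langle\hat g,C\hat g'\rangle,\qquad\langle\hat g,K_0\hat g'\rangle,\qquad\langle G,K_0G'\rangle\]
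differ by $\lessapprox r^{-1/2-\tau}$. By \eqref{eq:cs} and (ii),
\[|\langle G,K_1G'\rangle|\lessapprox\kappa^{-2}r^{-5\tau}=r^{-1/2-\tau},\qquad|\langle G,K_2G'\rangle|\lessapprox1/r.\]

Finally, by (ii), $\E_{\tilde\mu}G$ and $\E_{\tilde\nu}G'$ are at most some $\alpha$ with $1/\kappa\le\alpha\lessapprox1/\kappa$. Apply \eqref{eq:up} to the measures proportional to $(G+\alpha)\tilde\mu$ and $(G'+\alpha)\tilde\nu$. Their relative entropies are $O(\log r)$, so
\[\langle G,\tilde CG'\rangle\le O(\alpha^2\log r/\rho)\lessapprox r^{-1/2-\tau}.\]
Since $K_0=\tilde C-K_1-K_2$, we conclude that $\langle g,Cg'\rangle\lessapprox r^{-1/2-\tau}$. This contradicts \eqref{eq:main} once $\gamma$ is small compared with $\tau$.
\end{proof}

From now on $\gamma<1/10$ is fixed as in Proposition~\ref{prop:spiky}.

\begin{proof}[Proof of Lemma~\ref{lem:V}]
Take a maximal orthonormal family of spiky functions. Its orthogonal complement $U_0$ in $U$ contains no spiky function. Let $V$ consist of the functions in $C^\T U_0$ that are orthogonal to $1,\beta,\beta^2$. Its codimension in $C^\T U$ is at most $r^{1-2\gamma}+3$. Therefore
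\[\E_\mu\|C_x-PC_x\|_2^2=\|C(I-P)\|_F^2\le r\sigma^2+(r^{1-2\gamma}+3)/R^2\lesssim r^{-2\gamma},\]
which is (V1).

Each $F\in V$ equals $C^\T f$ for a unique $f\in U_0$, and $\|f\|_2\le\|F\|_2/\sigma$. By (R1), $F=\langle\eta,b\rangle$, where $\eta=B^\T\E_\mu[fa]$ depends linearly on $F$ and satisfies $|\eta|^2\le2\|F\|_2^2$. This gives (V2).

For (V3), let $\|F\|_2=1$ and $\nu(E)\ge r^{-10}$, and put $g=C1_E/\nu(E)$. Lemma~\ref{lem:pos} gives $\|g\|_1\lesssim r^{-1/2}$. As $|g|\le2$, also $\|g\|_2\lesssim r^{-1/4}$. Since $f/\|f\|_2$ is not spiky,
\[|\E_\nu[F\mid E]|=|\langle f,g\rangle|\le\sigma^{-1}\big(h\|g\|_1+r^{-2\gamma}\|g\|_2\big)\le h_0\]
for some $h_0\lesssim r^{1/4-\gamma}$. So neither $\{F>h_0\}$ nor $\{F<-h_0\}$ has measure $r^{-10}$ or more.
\end{proof}

\section{Proof of Lemma~\ref{lem:cover}}\label{sec:cover}

Let $X_1=\{x:d(x)\le1/2-\theta\}$. Markov's inequality gives $\mu(X_1)\ge2\theta$. Take $V,P,Q$ from Lemma~\ref{lem:V}.

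\subsection{Entries as quadratic forms}

\begin{lemma}\label{lem:enc}
There are unit vectors $z_x\in\mathbb R^{r+4}$ for $x\in X_1$, real symmetric matrices $O_y$ for $y\in Y$, and a number $\Lambda$ with $\sqrt r\le\Lambda\lesssim\sqrt r$, such that
\[s_x(y)=\langle z_x,O_yz_x\rangle\qquad\text{and}\qquad N_x(y,y')=\langle O_yz_x,O_{y'}z_x\rangle\]
have the following properties.
\begin{enumerate}
\item[(a)] $\E_\mu[1_{X_1}\|s_x-M_x\|_2^2]\lesssim r^{-2\gamma}$.
\item[(b)] For each $x\in X_1$, we have $\E_\nu\exp(N_x(y,y)/\Lambda)\le2$.
\item[(c)] For each $x\in X_1$, we have $|N_x(y,y')|\lesssim r^{1/2-\gamma}$ outside a set of pairs of $\nu\times\nu$-measure at most $3r^{-10}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a function $g$ on $Y$, write $T_g=\E_\nu[g\,bb^\T]$. If $g$ has mean zero and $|g|\le2$, then (R3) applied to $(1+g/2)\nu$ gives
\begin{equation}\label{eq:T}
\|T_g\|_\op\le2,\qquad\|T_g\|_F^2\le4L.
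\end{equation}
Let $\xi_x=B^\T a_x$, so that $C_x=\langle\xi_x,b\rangle$. By (R1) applied to a point mass, $|\xi_x|^2\le5$. Put $A_y=\E_{y'\sim\nu}[\langle Qb_y,Qb_{y'}\rangle\,b_{y'}b_{y'}^\T]$. Then
\[\langle\xi_x,A_y\xi_x\rangle=P(C_x^2)(y),\qquad A_y\xi_x=T_{C_x}Q^\T Qb_y,\]
where $C_x^2$ is the entrywise square. Define
\[z_x=\sqrt{\frac\theta3}\left(\frac{\xi_x}{\sqrt{1-2d(x)}},\ \sqrt{d(x)},\ 1,\ *\right),\qquad O_y=\frac3\theta\operatorname{diag}(A_y,\,1,\,\beta(y),\,0).\]
The last coordinate is chosen to make $z_x$ a unit vector, which is possible as $1-2d(x)\ge2\theta$. We obtain
\begin{align*}
s_x&=\frac{P(C_x^2)}{1-2d(x)}+d(x)+\beta,\\
N_x(y,y')&=\frac3\theta\left(\frac{\langle A_y\xi_x,A_{y'}\xi_x\rangle}{1-2d(x)}+d(x)+\beta(y)\beta(y')\right).
\end{align*}

(a) Let $\pi=d(x)+\beta$. The identity $M_x^2=M_x$ reads $C_x^2=(1-2\pi)C_x+\pi-\pi^2$. By (V1), $P(\pi-\pi^2)=0$. Hence
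\[s_x-M_x=(PC_x-C_x)-\frac{2P(\beta C_x)}{1-2d(x)}.\]
The first term is controlled by (V1). For the second, $\|P(\beta C_x)\|_2=|QT_\beta B^\T a_x|$. By \eqref{eq:T} and (R1), its mean square is at most $64L/R^2\lesssim r^{-1/2}$.

(b) By \eqref{eq:T}, $|A_y\xi_x|^2=b_y^\T Wb_y$ for some $W\succeq0$ with $\|W\|_\op=O(1)$ and $\tr W=O(L)$. By \eqref{eq:split}, the mean of $b_y^\T Wb_y$ on any set $E$ is $O(L(1+\log(1/\nu(E))))$. Therefore, for an absolute constant $c$ and all $t\ge0$,
\begin{equation}\label{eq:tail}
\nu\big(|A_y\xi_x|^2>cL(1+t)\big)\le e^{-t}.
\end{equation}
This gives (b), with $\Lambda$ a large constant times $L/\theta^2$.

(c) For fixed $y'$, the function $y\mapsto\langle A_y\xi_x,A_{y'}\xi_x\rangle=\langle Qb_y,QT_{C_x}A_{y'}\xi_x\rangle$ lies in $V$ and has norm at most $4|A_{y'}\xi_x|$. By \eqref{eq:tail}, this norm is $\lesssim r^{1/4}$ for all $y'$ outside a set of measure $r^{-10}$. Now apply (V3).
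\end{proof}

\subsection{Rows as approximate joint eigenvalues}

Let $e_1,e_2,\dots$ be an orthonormal basis of the row space of $M$ in $L^2(\nu)$. Let $f(x)$ be the coordinate vector of $M_x$ in this basis, so that $|f(x)|\le1$. Put $\ell=\theta^4\sqrt r$.

\begin{lemma}\label{lem:eig}
There are an integer $0\le n\le2\ell$ and Hermitian matrices $H_i$ on $(\mathbb C^{r+4})^{\otimes n}$ such that
\[\E_\mu\Big[1_{X_1}\sum_i\big|(H_i-f_i(x)I)\,z_x^{\otimes n}\big|^2\Big]\lesssim r^{-\gamma}.\]
\end{lemma}

\begin{proof}
Let $k_0=\lceil1/\gamma\rceil$. Let $q$ be the polynomial with $q(0)=0$ and $q(1)=1$ whose derivative is proportional to $(u(1-u))^{k_0-1}$. Define
\[\psi(s)=q\left(\frac{\sin\omega s}{\sin\omega}\right),\qquad\omega=\frac1{4k_0}\sqrt{\frac\ell\Lambda}.\]
Then $\psi$ fixes $0$ and $1$, and its derivatives of orders $1,\dots,k_0-1$ vanish at both points. It is a finite sum $\psi(s)=\sum_tc_te^{\mathrm its}$, with $c_{-t}=\overline{c_t}$ and with all frequencies satisfying $t^2\le\ell/(4\Lambda)\le1$. As $1/\omega\lesssim1$, we have $\Gamma:=\sum_t|c_t|\lesssim1$. For every $k\ge0$ and every real $s$,
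\begin{equation}\label{eq:der}
|\psi^{(k)}(s)|\le\Gamma\left(\frac{\ell}{4\Lambda}\right)^{k/2}.
\end{equation}

Let $n$ be a Poisson random variable of mean $\ell$, and define the Hermitian matrices
\[\Psi_y=\sum_tc_t\left(I+\frac{\mathrm it}\ell O_y\right)^{\otimes n},\qquad H_i=\E_{y\sim\nu}[e_i(y)\Psi_y].\]
Fix $x\in X_1$, omit it from $s_x$ and $N_x$, and put $v=z_x^{\otimes n}$. Since $\E_n(1+\zeta/\ell)^n=e^\zeta$ for every complex $\zeta$, we have $\E_n\langle v,\Psi_yv\rangle=\psi(s(y))$ and
\begin{align*}
\E_n\langle\Psi_yv,\Psi_{y'}v\rangle&=\sum_{t,t'}\overline{c_t}\,c_{t'}\exp\left(-\mathrm its(y)+\mathrm it's(y')+\frac{tt'N(y,y')}\ell\right)=\sum_{k\ge0}Z_k(y,y'),\\
\text{where}\quad Z_k(y,y')&=\frac{\psi^{(k)}(s(y))\,\psi^{(k)}(s(y'))\,N(y,y')^k}{k!\,\ell^k}.
\end{align*}
Let $P_0(y,y')=\sum_ie_i(y)e_i(y')$ be the projection onto the row space, and note that $\E_{y,y'}P_0(y,y')^2\le r$. Expanding the squares gives
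\begin{equation}\label{eq:err}
\E_n\sum_i|(H_i-f_i(x)I)v|^2=\|P_0\psi(s)-M_x\|_2^2+\sum_{k\ge1}\E_{y,y'}[P_0(y,y')Z_k(y,y')].
\end{equation}
The first term is at most $\Gamma^2\|s-M_x\|_2^2$, because $M_x=\psi(M_x)=P_0M_x$.

Suppose $1\le k<k_0$. By the Schur product theorem $Z_k\succeq0$, so the $k$th term is at most $\E_yZ_k(y,y)$. As $M_x$ takes only the values $0$ and $1$, we have $|\psi^{(k)}(s)|\le\Gamma\min\{1,|s-M_x|\}$. Cauchy--Schwarz and Lemma~\ref{lem:enc}(b) then give
\[\E_yZ_k(y,y)\le\Gamma^2\|s-M_x\|_2\,\big(\E_y(N(y,y)/\ell)^{2k}\big)^{1/2}\lesssim\|s-M_x\|_2.\]

For the remaining terms, put $u=|N(y,y')|/(4\Lambda)$. By \eqref{eq:der},
\[\sum_{k\ge k_0}|Z_k(y,y')|\le\Gamma^2\min\{1,u^{k_0}\}\,e^u.\]
Outside the exceptional set of Lemma~\ref{lem:enc}(c), this is $\lesssim r^{-\gamma k_0}\le1/r$. So these pairs contribute $\lesssim r^{-1/2}$ to \eqref{eq:err}. Next, $2|N(y,y')|\le N(y,y)+N(y',y')$ implies $\E e^{4u}\le2$. By H\"older's inequality, the exceptional pairs contribute at most $\Gamma^2\sqrt r\,(6r^{-10})^{1/4}\lesssim r^{-2}$.

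Averaging over $x$ and using Lemma~\ref{lem:enc}(a), we get the required bound in expectation over $n$. The lemma follows since $\Pr(n\le2\ell)\ge1/2$.
\end{proof}

It remains to see that approximate joint eigenvalues have a small covering number.

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Put $\eta=\theta/10$. We now choose $\varepsilon$ so small that the bound in Lemma~\ref{lem:eig} is at most $\theta\eta^2$. Then there is a set $X_2\subseteq X_1$ with $\mu(X_2)\ge\theta$ such that, for $x\in X_2$, the vectors $v=z_x^{\otimes n}$ and $f=f(x)$ satisfy
\[|\mathbf Hv-v\otimes f|\le\eta,\qquad\text{where }\mathbf Hv=(H_1v,H_2v,\dots).\]

Let $\Pi$ be the spectral projection of $\mathbf H^*\mathbf H=\sum_iH_i^2$ for the interval $[0,4]$, and let $u=v-\Pi v$. Then $|u|\le|\mathbf Hu|/2$. Using that the $H_i$ are Hermitian,
\[|\mathbf Hu|^2=\langle\mathbf Hu,\mathbf Hv\rangle\le\Big|\Big\langle u,\sum_if_iH_iv\Big\rangle\Big|+\eta|\mathbf Hu|\le|u|^2+\eta|u|+\eta|\mathbf Hu|.\]
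Hence $|\mathbf Hu|\le2\eta$. The vector $(\langle v,H_iv\rangle)_i$ is within $\eta$ of $f$, and it is within $2|\mathbf Hu|\le4\eta$ of $(\langle v,\Pi H_i\Pi v\rangle)_i$. Thus every $f(x)$ with $x\in X_2$ is within $\theta/2$ of the set
\[W=\big\{(\langle w,\Pi H_i\Pi w\rangle)_i:|w|=1\big\}.\]

We have $\sum_i(\Pi H_i\Pi)^2\preceq\Pi(\sum_iH_i^2)\Pi\preceq4I$. So the matrix Khintchine inequality gives
\[\E_g\sup_{f\in W}\langle g,f\rangle\le\E_g\Big\|\sum_ig_i\Pi H_i\Pi\Big\|_\op=O\big(\sqrt{\ell\log r}\big).\]
By Sudakov's inequality, $W$ is covered by $\exp(O(\theta^{-2}\ell\log r))\le\exp(\theta\sqrt r)$ balls of radius $\theta/2$. Doubling the radii covers the rows in $X_2$.
\end{proof}

\section{Final remarks}

\subsection{Open problems}

Conjecture~\ref{conj} remains far out of reach of this argument. Our value of $\varepsilon$ is very small, and we have not tried to optimize it.

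The hypothesis on the entries was used in two essential ways. Their boundedness keeps the second extremal pair in Proposition~\ref{prop:spiky} close to the first. The fact that they take only two values gives the quadratic forms of Lemma~\ref{lem:enc} and the function $\psi$. For sparse matrices with nonnegative integer entries the square root cannot be avoided when one looks for zeros: if $S$ and $T$ range over the subsets of $\{1,\dots,r\}$ of size $\lfloor\sqrt r/10\rfloor$, then the matrix $(|S\cap T|)$ has rank at most $r$ and is mostly zero, yet all its zero submatrices have density $\exp(-\Omega(\sqrt r))$.

Lemma~\ref{lem:enc} uses the Schur square once, to lower the variance of an estimate for an entry from about $r$ to about $\sqrt r$. It would be interesting to know whether higher Schur powers allow this step to be repeated.

\begin{problem}
Does every $(0,1)$-matrix $M$ of rank $r$ satisfy $\cc(M)\le r^{o(1)}$? Can one at least prove $\cc(M)\le r^{1/3+o(1)}$?
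\end{problem}

\end{document}
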